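# Random Paths to Stability Take $n^{\Theta(n)}$ Steps in Almost Every Market

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the basic decentralized process for stable marriage, in which a random blocking pair is resolved in every step. It reaches a stable matching with probability 1, and exponential lower bounds on the time are known for specially constructed markets. We determine the order of the exponent for typical markets. With $n$ men, $n$ women and uniformly random preferences, almost every market has the following property: from *every* unstable matching, the process needs $n^{\Theta(n)}$ steps with probability $1-o(1)$. No market needs more than $n^{O(n)}$ steps in expectation, so typical markets are as slow as the worst ones, up to the constant in the exponent. Approximate stability is also slow. From the empty matching, it takes $(1/\varepsilon)^{\Theta(n)}$ steps to get below $\varepsilon n^2$ blocking pairs, for all $\varepsilon$ between $n^{-2}$ and a small constant. The latter lower bound tolerates bounded bias in the preferences and in the dynamics. It also applies to locally stable matching in dense random networks with any kind of memory.

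## 1 Introduction

Stable matching is used both to design centralized clearinghouses and to predict the outcome of markets that have none. The second use rests on a dynamic argument: as long as two agents prefer each other to their partners, they will eventually meet and deviate, so the market can only come to rest in a stable state.

Consider sets $U$ and $W$ of $n$ men and $n$ women. Every agent ranks all agents of the other side strictly and prefers any partner to being single. A man and a woman form a *blocking pair* of a matching if each prefers the other to his or her current situation. A matching without blocking pairs is *stable*.

**Definition 1 (Random Dynamics).** In every step, a blocking pair is chosen uniformly at random and *resolved*: its agents are matched to each other, and their former partners become single. The *convergence time* $T$ is the number of steps until the matching is stable.

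Roth and Vande Vate [13] proved that $T$ is finite with probability 1. Hoefer and Wagner [7] extended this guarantee to agents who discover partners through a social network and recall former partners at random. Such guarantees justify stability as a prediction only if $T$ is moderate. There are markets in which $T$ is exponential [1, 14], but their preferences are designed for this purpose. This leaves open whether slow convergence is exceptional or typical.

**Definition 2 (Uniform Market).** In a uniform market, the $2n$ preference lists are independent, uniformly random permutations.

We show that slow convergence is typical, and that the time is even superexponential.

### 1.1 Results and Contribution

In Section 3 we show that instability sustains itself. Start a uniform market from any matching chosen independently of the preferences, and let $n^{-2}\le\varepsilon\le\varepsilon_0$ for a small constant $\varepsilon_0$. Then at least $\varepsilon n^2$ pairs block throughout the first $(1/\varepsilon)^{\Omega(n)}$ steps (Theorem 1). In particular, a constant fraction of all pairs blocks for an exponentially long time. The result allows bounded bias in the preferences and bounded, history-dependent bias in the choice of blocking pairs. It yields a lower bound of $n^{\Omega(n)}$ for the local dynamics of [7] in dense random networks, whatever the agents remember (Corollary 1).

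In Section 4 we prove our main result (Theorem 2). In almost every market, $T\ge n^{\Omega(n)}$ holds with probability $1-o(1)$ from every unstable initial matching. The initial matching may be chosen with full knowledge of the preferences. For example, it may be a stable matching in which one couple has been separated. To our knowledge, no superpolynomial lower bound had been proved for uniform markets, and the best bound for worst-case markets was $2^{\Omega(n)}$.

In Section 5 we give upper bounds of $n^{O(n)}$ and $(1/\varepsilon)^{O(n)}$. Hence both lower bounds for uniform markets are tight up to the constant in the exponent.

### 1.2 Related Work

Stable matchings exist by the theorem of Gale and Shapley [4]. Knuth [9] showed that resolving blocking pairs can cycle, and Roth and Vande Vate [13] showed that a path to stability always exists. Ackermann et al. [1] constructed markets and initial matchings for which random dynamics take $2^{\Omega(n)}$ steps. Polynomial bounds are known for correlated preferences and some related classes [1, 8, 14].

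The closest work is that of Rudov [14]. He shows that a market with a unique stable matching can be augmented by a small fraction of suitably designed agents so that small deviations from stability take exponentially long to repair. For random markets he reports simulations, in which the process typically moves far from stability even from an almost stable start. Theorem 2 proves that this slow recovery occurs in almost every large market. Earlier simulations are due to Boudreau [2]. Lage-Castellanos and Mulet [10] study the stationary state of a related encounter process by methods of statistical physics.

For locally stable matching, Hoefer [6] showed that random memory can give polynomial convergence time under correlated preferences. For general preferences, Hoefer and Wagner [7] prove convergence with probability 1 and note that the worst-case bound of [1] carries over.

We use three known ideas. Hitting times are bounded by exponential potentials, as in Hajek [5]; the proofs in [1, 14] also rest on a drift away from stability. Lemma 5 adapts the first-moment integral of Knuth [9] and Pittel [11]. The short path in Theorem 3 steers towards a fixed stable matching, as in Diamantoudi et al. [3]. The main new tool is the capped potential of Lemma 3.

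## 2 Preliminaries

### 2.1 Markets and Dynamics

Every pair $p=(u,w)\in U\times W$ has a *cost* $x(p)\in(0,1)$ for $u$ and a cost $y(p)\in(0,1)$ for $w$. Agents prefer smaller costs. There is also a set $\Gamma\subseteq U\times W$ of pairs who always know each other. We fix a constant $\kappa\ge1$.

A random market is *$\kappa$-smooth* if

- the triples $(x(p),y(p),\mathbf 1[p\in\Gamma])$ are independent across pairs,
- each $(x(p),y(p))$ has density at most $\kappa$, and
- $\Pr[p\in\Gamma,\ x(p)<a,\ y(p)<b]\ge ab/\kappa$ for all $p$ and all $a,b\in[0,1]$.

The uniform market is the case of independent uniform costs and $\Gamma=U\times W$.

In *$\kappa$-fair dynamics*, every blocking pair receives a weight in $[0,1]$ in each step, and one pair is resolved with probability proportional to its weight. The weights may depend on the market and on the history, including any auxiliary randomness. The only requirement is that blocking pairs in $\Gamma$ have weight at least $1/\kappa$. Random dynamics are 1-fair.

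Throughout, $n$ is sufficiently large and $\log$ has base 2. The phrase *with high probability* (w.h.p.) refers to the choice of the market and means with probability $1-o(1)$. In statements about the dynamics, the market is fixed. We write $M'$ for the successor of $M$, and one-step expectations are conditional on the history.

### 2.2 Levels and Regularity

Fix a matching $M$. Let $x_u$ and $y_w$ be the current costs of the agents, where a single agent has cost 1. Then $p=(u,w)$ blocks if and only if $x(p)<x_u$ and $y(p)<y_w$. We write
$$X(U')=\sum_{u\in U'}x_u,\qquad Y(W')=\sum_{w\in W'}y_w,\qquad S=\sqrt{X(U)Y(W)}.$$

For a pair $p$ let $z(p)=\sqrt{x(p)y(p)}$. We group the single men and women arbitrarily into *virtual couples*, which are assigned $x=y=z=1$. Together with the edges of $M$, this gives $n$ *couples*. The *level* of a pair or couple is $\ell=\lfloor\log(1/z)\rfloor$. Agents inherit $z$ and $\ell$ from their couple.

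Let $U_i$ and $W_i$ be the men and women of level $i$, and put
$$N_i=|U_i|=|W_i|,\qquad H_j=\sum_{i<j}N_i,\qquad q_i=\sqrt{X(U_{\ge i})\,Y(W_{\ge i})}.$$
Thus $q_0=S$. If a set $P$ of couples consists of men $U'$ and women $W'$, then by Cauchy–Schwarz
$$\sqrt{X(U')Y(W')}\ \ge\ \sum_{e\in P}z(e).\tag{1}$$
For $\vartheta<1$, resolving $p=(u,w)$ changes the number of couples with $z>\vartheta$ by
$$\mathbf 1[z(u)\le\vartheta]+\mathbf 1[z(w)\le\vartheta]-\mathbf 1[z(p)\le\vartheta].\tag{2}$$
For $\vartheta=2^{-j}$, this is the change of $H_j$.

The dynamics revisit the same pairs many times, so we need properties of the market that hold in all states at once. Let $\Delta=n^{5/4}$. For $a\in[0,1]^U$ and $b\in[0,1]^W$, let $B(a,b)$ be the set of pairs $p=(u,w)$ with $x(p)<a_u$ and $y(p)<b_w$. A market is *regular* if the following hold for all $a$ and $b$.

- **(R1)** $|B(a,b)\cap\Gamma|\ge\frac1{2\kappa}\big(\sum a_u\big)\big(\sum b_w\big)-\Delta$.
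- **(R2)** For all $j\ge0$, at most $32\kappa\,2^{-3j/2}\big(\sum a_u^{1/4}\big)\big(\sum b_w^{1/4}\big)+\Delta$ pairs of $B(a,b)$ have level at least $j$.
- **(R3)** For all $j\ge1$, at most $6\kappa j4^{-j}n^2+\sqrt n$ pairs have level at least $j$.

**Lemma 1.** *A $\kappa$-smooth market is regular w.h.p.*

*Proof.* Let $Z$ be a sum of independent indicators with mean $\mu$. Markov's inequality for $e^{\pm Z}$ gives
$$\Pr[Z\ge2\mu+t]\le e^{-t},\qquad \Pr[Z\le\mu/2-t]\le e^{-t}.\tag{3}$$
The mean of the count in (R1) is at least twice the main term. In (R2) it is at most half the main term, as we see by integrating $\mathbf 1[xy\le4^{-j}]\le(4^{-j}/xy)^{3/4}$. The same holds in (R3), since the region $xy\le r$ of the unit square has area $r(1+\ln(1/r))$.

Apply (3) for all $j\le\lceil2\log n\rceil$ and all $a,b$ whose entries are multiples of $n^{-8}$. Use $t=\Delta/2$ for the $e^{O(n\log n)}$ events in (R1) and (R2), and $t=\sqrt n/2$ for the $O(\log n)$ events in (R3). A union bound covers them all. Rounding general $a,b$ down for (R1) and up for (R2) changes the main terms by $O(1)$. Larger $j$ follow by monotonicity, since the main terms are $o(1)$ at $j=\lceil2\log n\rceil$. ∎

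In a regular market, the following hold for every matching and all $U'\subseteq U$ and $W'\subseteq W$. By (R1),
$$\#\{\text{blocking pairs in }\Gamma\cap(U'\times W')\}\ \ge\ \frac{X(U')Y(W')}{2\kappa}-\Delta.\tag{4}$$
Applying this to the better of $U'\times W$ and $U\times W'$ gives
$$\#\{\text{blocking pairs in }\Gamma\text{ meeting }U'\cup W'\}\ \ge\ \frac{S\sqrt{X(U')Y(W')}}{2\kappa}-\Delta.\tag{5}$$
By (R2) and Hölder's inequality, the number of blocking pairs of level at least $j$ in $U'\times W'$ is at most
$$32\kappa\,\big(4^{-j}|U'||W'|\big)^{3/4}\big(X(U')Y(W')\big)^{1/4}+\Delta.\tag{6}$$

We also use a standard drift bound.

**Lemma 2.** *Let $V_t\ge0$ be an adapted process with deterministic $V_0$, let $\tau$ be a stopping time, and let $A,B>0$. Suppose that the conditional expectation of $V_{t+1}$ is at most $V_t+A$ whenever $t<\tau$. Then $\Pr[\tau\le t,\ V_\tau\ge B]\le(V_0+tA)/B$.*

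*Proof.* We have $\mathbb E V_{\min(t,\tau)}\le V_0+tA$. Apply Markov's inequality. ∎

## 3 Persistence of Instability

By (1) and (4), there are many blocking pairs as long as many couples have low level. We show that this situation lasts for a very long time.

We first describe the idea. A step between two matched agents creates two singles. A single, in turn, is likely to break up a well-matched couple. Both effects push couples to low levels, but there are two obstacles to a proof.

First, a large group of badly matched agents rematches very quickly, and its fluctuations can outweigh the slow breakup of good couples. We therefore cap the potential, so that it ignores a threshold $j$ once $H_j$ is large. Second, couples of extremely high level are almost never broken up. A second potential shows that such couples do not accumulate.

In Sections 3.1 and 3.2, the market is regular and the dynamics are $\kappa$-fair. We choose a small constant $\gamma=\gamma(\kappa)\le1/10$ in the proof of Lemma 3, and then a sufficiently large constant $J_0=J_0(\kappa,\gamma)$. Our parameters are an integer $J$ and a real $\alpha$ with
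$$J_0\le J\le\frac{\log n}{100},\qquad D=\Big\lfloor\frac{\gamma J}{40}\Big\rfloor,\qquad L=J+D,\qquad 2^{-D/20}\le\alpha\le1.\tag{7}$$

### 3.1 Two Potentials

Let $\theta=2^{-J}\ge n^{-1/100}$. For $j\ge0$ put
$$\lambda_j=2^{\gamma(j-J)},\qquad f_j=1+\lambda_j,\qquad\omega_j=\frac{\lambda_j}{f_j},\qquad s_j=n\theta\,\lambda_j^{-4/5},\qquad h_j=\lfloor2^js_j\rfloor+1.$$
Then $2^js_j\le h_j\le2^{j+1}s_j$, and $h_j>n$ for $j\ge J$. The first potential is
$$F(M)=\prod_{j=1}^{L}\Big(\frac{f_{j-1}}{f_j}\Big)^{\min(H_j,h_j)}.$$

**Lemma 3.** *If $q_J\ge n\theta^{1+\gamma/10}$, then $\mathbb E F(M')\le F(M)$.*

*Proof.* In this proof, constants in $O(\cdot)$ depend only on $\kappa$, and in particular not on $\gamma$.

For a blocking pair $p$, write $F(M')/F(M)=g(p)d(p)$. Here $g(p)\ge1$ collects the factors for which $H_j$ falls, and $d(p)\le1$ those for which $H_j$ rises. Summing over blocking pairs, define
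$$\mathrm{Gain}=\sum_p(g(p)-1),\qquad\mathrm{Loss}=\sum_{p\in\Gamma}(1-d(p)).$$
Since $gd-1\le(g-1)-(1-d)$, it suffices to prove $\mathrm{Gain}\le\mathrm{Loss}/\kappa$.

*Step 1: Two bounds on the gain.* For $p=(u,w)$ let $i(p)=\min(\ell(u),\ell(w))$. Call $j\le L$ *active* for $p$ if $\max(\ell(u),\ell(w))<j\le\ell(p)$ and $H_j\le h_j$. By (2), $g(p)$ is the product of $f_j/f_{j-1}$ over the active $j$. The product of the active factors before $j$ is at most $f_{j-1}/f_{i(p)}$. Telescoping gives
$$g(p)-1\ \le\sum_{j\text{ active}}\frac{f_j-f_{j-1}}{f_{i(p)}}\ \le\ \gamma\sum_{j\text{ active}}\frac{\lambda_j}{f_{i(p)}}.\tag{8}$$
We sum (8) using (6). The additive terms $\Delta$ contribute $O(L^3\lambda_L\Delta)=o(n^{3/2})$ in total, and we omit them in (9) and (10).

First consider the pairs whose agents have levels $i\le i'$, in either order. Let
$$R_{ii'}=X(U_i)Y(W_{i'})+X(U_{i'})Y(W_i).$$
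By AM–GM and (1), $R_{ii'}\ge2^{-i-i'-1}N_iN_{i'}$. So for $j>i'$, the main term of (6) for these pairs is $O(2^{-3(j-i)/4}R_{ii'})$. Since $\lambda_j/f_i=2^{\gamma(j-i)}\omega_i$, the sum over $j$ is geometric. The total gain of these pairs is
$$O(\gamma\,\omega_iR_{ii'}).\tag{9}$$

Next consider all pairs with $i(p)\ge k$, for some $k\ge0$. If $j$ is active, both agents have level in $[k,j)$, and each side has at most $H_j\le2^{j+1}s_j$ such agents. The main term of (6) is therefore $O(s_j^{3/2}q_k^{1/2})$. The sequence $\lambda_js_j^{3/2}=(n\theta)^{3/2}\lambda_j^{-1/5}$ is geometric with ratio $2^{-\gamma/5}$. Summing it costs a factor $O(1/\gamma)$, which cancels the $\gamma$ in (8). The total gain of these pairs is
$$O\big(\lambda_ks_k^{3/2}q_k^{1/2}\big).\tag{10}$$

*Step 2: Combining the bounds.* Let $K\in\{0,\dots,L\}$ be maximal such that $H_j<h_j$ for all $1\le j\le K$. Define
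$$Q=\sum_{u\in U,\,w\in W}x_uy_w\,\omega_{\min(\ell(u),\ell(w),K)}=\omega_0S^2+\sum_{i=1}^K(\omega_i-\omega_{i-1})\,q_i^2.$$
We claim that
$$\mathrm{Gain}\le O(\gamma^{1/10})\,Q+o(n^{3/2}).\tag{11}$$
If $K=L$, this follows by summing (9), since only levels below $L$ contribute.

Suppose $K<L$. Then $n\ge H_{K+1}\ge h_{K+1}$, so $K<J$. For $i\le K$ we have $Q\ge\omega_iq_i^2\ge\lambda_iq_i^2/2$, and hence
$$q_i\le2^{\gamma(K-i)/2}\sqrt{2Q/\lambda_K}.$$
By (1), $N_i\le2^{i+1}q_i$. Therefore
$$s_K\le2s_{K+1}\le2^{-K}H_{K+1}\le\sum_{i\le K}2^{i+1-K}q_i=O\big(\sqrt{Q/\lambda_K}\big).$$
It follows that $\lambda_Ks_K^{3/2}q_K^{1/2}=O(Q)$.

Let $k$ be minimal with $\lambda_k\ge\gamma^{-1/2}\lambda_K$. For $i<k$ we have $\omega_i\le\gamma^{-1/2}\omega_{\min(i,K)}$. So by (9), the pairs with $i(p)<k$ gain $O(\gamma^{1/2})Q$. Moreover, $\lambda_ks_k^{3/2}\le\gamma^{1/10}\lambda_Ks_K^{3/2}$ and $q_k\le q_K$. So by (10), the other pairs gain $O(\gamma^{1/10})Q$. This proves (11).

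*Step 3: Loss at the thresholds up to $K$.* Let $i=\min(i(p),K)$. Resolving $p$ raises $H_1,\dots,H_i$, and these are below their caps. Thus $1-d(p)\ge1-f_0/f_i\ge\omega_i-\omega_0$. By (4),
$$\mathrm{Loss}\ \ge\ \sum_{i=1}^K(\omega_i-\omega_{i-1})\Big(\frac{q_i^2}{2\kappa}-\Delta\Big)\ \ge\ \frac{Q-\lambda_0S^2}{2\kappa}-\Delta.$$
We now fix $\gamma$ so that the coefficient of $Q$ in (11) is at most $1/(4\kappa^2)$. Then
$$\mathrm{Gain}\le\frac{\mathrm{Loss}}{2\kappa}+\lambda_0S^2+n^{3/2}.$$
If $S\ge s_0$, then (10) with $k=0$ also gives $\mathrm{Gain}\le O(\lambda_0s_0S)+n^{3/2}$. In all cases,
$$\mathrm{Gain}\le\frac{\mathrm{Loss}}{2\kappa}+O\big(\lambda_0S\min(S,s_0)\big)+n^{3/2}.\tag{12}$$

*Step 4: Loss at the threshold $J$.* Since $h_J>n$, every step that raises $H_J$ has $1-d(p)\ge1-f_{J-1}/f_J\ge\gamma/4$.

Suppose $S\le n\theta^{1-\gamma/4}$. Every pair with $i(p)\ge J$ raises $H_J$. By (4) and the hypothesis,
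$$\mathrm{Loss}\ge\frac{\gamma}{16\kappa}\,n^2\theta^{2+\gamma/5},\qquad\text{whereas}\qquad\lambda_0S^2\le n^2\theta^{2+\gamma/2}.$$

Suppose instead $S>n\theta^{1-\gamma/4}$, so that $q_JS\ge n^2\theta^{2-3\gamma/20}$. By (5), at least $q_JS/(2\kappa)-\Delta$ blocking pairs in $\Gamma$ contain an agent of level at least $J$. By (R3), all but $O(J\theta^2n^2)$ of these pairs have level below $J$ and thus raise $H_J$. For large $J_0$ we obtain
$$\mathrm{Loss}\ge\frac{\gamma}{16\kappa}\,q_JS,\qquad\text{whereas}\qquad\lambda_0s_0S=n\theta^{1+\gamma/5}S\le\theta^{\gamma/10}q_JS.$$

In both cases, the last two terms of (12) sum to at most $\mathrm{Loss}/(2\kappa)$ when $J_0$ and $n$ are large. ∎

The second potential controls the very high levels. Let $I$ be the set of integers $j$ with $L+D\le j<0.51\log n$. Put $\rho=2^{D/2}$, $m_j=n2^{-(j-L)/4}$, and
$$G(M)=\prod_{j\in I}\big(1+\rho^{\,N_j-2m_j}\big).$$
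We call $M$ *crowded* if $N_j\ge2m_j$ for some $j\in I$.

We have $\sum_{j\in I}2m_j\le13n2^{-D/4}\le\alpha n/100$. By (R3), at most $\alpha n/100$ pairs have level at least $0.51\log n$. Together with $2^{|I|}\le n$, this gives
$$\rho^{\,n-H_{L+D}-\alpha n/50}\ \le\ G(M)\ \le\ n\,\rho^{\,n-H_{L+D}}.\tag{13}$$
For the same reasons, if $M$ is not crowded, then $G(M)\le n$ and $H_{L+D}\ge n-\alpha n/50$.

**Lemma 4.** *If $M$ is crowded and $H_L\ge\alpha n/4$, then $\mathbb E G(M')\le(1-n^{-2})\,G(M)$.*

*Proof.* Let $\pi_j=\rho^{N_j-2m_j}/(1+\rho^{N_j-2m_j})$. In one step, at most one $N_j$ with $j\in I$ rises, and it rises by one. Its factor in $G$ is multiplied by at most $1+\rho\pi_j$. At most two of the $N_j$ fall, and each of their factors is multiplied by at most $1-\pi_j/2$. Hence
$$\frac{G(M')}{G(M)}-1\ \le\ \sum_{j\in I}\pi_j\Big(\rho\,\mathbf 1[N_j\text{ rises}]-\tfrac14\mathbf 1[N_j\text{ falls}]\Big).$$
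We sum this over all blocking pairs with their weights, treating each $j$ separately.

If $N_j<m_j$, then $\pi_j\le\rho^{-m_j}\le2^{-\sqrt n}$. All such $j$ together contribute at most 1.

Now let $N_j\ge m_j$, and put
$$e_j=\alpha n^2\,4^{-j}\,2^{3(j-L)/4}\ \ge\ n^{1.34}.$$
By (1), $S\ge\alpha n2^{-L-2}$. By (1) and (5), at least $e_j/(16\kappa)-\Delta$ blocking pairs in $\Gamma$ contain an agent of level $j$. Each of them lowers $N_j$, unless the pair itself has level $j$. Only pairs of level $j$ can raise $N_j$.

Let $r_j$ be the number of pairs of level $j$. Since $\rho/\alpha\le2^{0.55D}\le2^{0.55(j-L)}$, (R3) gives
$$\rho\,r_j\le6\kappa j\,2^{-(j-L)/5}e_j+n\le6\kappa(L+D)2^{-D/5}e_j+n.$$
The coefficient of $e_j$ tends to 0 as $J$ grows. So level $j$ contributes at most
$$\pi_j\Big(\rho\,r_j-\frac1{4\kappa}\Big(\frac{e_j}{16\kappa}-\Delta-r_j\Big)\Big)\le-\pi_jn.$$

Since $M$ is crowded, some $\pi_j$ is at least $1/2$. The weighted sum is thus at most $1-n/2\le-1$, and the total weight is at most $n^2$. ∎

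### 3.2 Length of Sequences

Each potential maintains the condition that the other one needs.

**Proposition 1.** *Assume (7) and $H_J(M_0)\ge\alpha n$. Let $\tau$ be the first time at which $H_L<\alpha n/4$ or $H_{L+D}<3\alpha n/4$. Then*
$$\Pr[\tau\le t]\le2(t+1)\,2^{-\gamma D\alpha n/5}.$$
*Before time $\tau$, there are always at least $8^{-J}n^2$ blocking pairs in $\Gamma$.*

*Proof.* Before time $\tau$ we have $S\ge\alpha n2^{-L-2}$ by (1). The second statement then follows from (4) and (7).

Consider $F$ before time $\tau$. If $H_J<\alpha n/2$, then at least $\alpha n/4$ couples have level in $[J,L+D)$. By (1),
$$q_J\ge\tfrac14\alpha n\theta\,2^{-2D}\ge n\theta\,2^{-3D}\ge n\theta^{1+\gamma/10},$$
so Lemma 3 applies. If $H_J\ge\alpha n/2$, then the factors with $j>J$ show that $F\le(f_L/2)^{-\alpha n/2}$. One step multiplies $F$ by at most $f_L$.

Thus Lemma 2 applies with $A=f_L(f_L/2)^{-\alpha n/2}\ge F(M_0)$. If $H_L<\alpha n/4$, then $F\ge f_L^{-\alpha n/4}$. Since $f_L\ge2^{\gamma D}$, and $\gamma D$ and $\alpha n$ are large,
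$$\Pr[\tau\le t,\ H_L(M_\tau)<\alpha n/4]\le(t+1)\,2^{\alpha n/2}f_L^{\,1-\alpha n/4}\le(t+1)\,2^{-\gamma D\alpha n/5}.$$

Now consider $G$ before time $\tau$. If $M$ is crowded, Lemma 4 applies. Otherwise $G(M')\le\rho n$. So Lemma 2 applies with $A=n\rho^{(1-\alpha)n+1}$, and $G(M_0)\le A$ by (13). If $H_{L+D}<3\alpha n/4$, then (13) gives $G\ge\rho^{(1-0.77\alpha)n}$. Hence
$$\Pr[\tau\le t,\ H_{L+D}(M_\tau)<3\alpha n/4]\le(t+1)\,n\rho^{1-0.23\alpha n}\le(t+1)\,2^{-\gamma D\alpha n/5}.$$
Adding the two bounds proves the proposition. ∎

### 3.3 Approximate and Local Stability

Let $T_\varepsilon$ be the first time at which fewer than $\varepsilon n^2$ pairs of $\Gamma$ block. For $\Gamma=U\times W$ and $\varepsilon=n^{-2}$, this is the convergence time $T$.

**Theorem 1.** *For every $\kappa$ there are $c,\varepsilon_0>0$ with the following property. Fix an initial matching and draw a $\kappa$-smooth market. W.h.p., for all $\kappa$-fair dynamics and all $\varepsilon\in[n^{-2},\varepsilon_0]$,*
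$$\Pr\big[T_\varepsilon\ge(1/\varepsilon)^{cn}\big]\ge1-\varepsilon^{cn}.$$

*Proof.* The edges of the initial matching have level at least $J_0$ independently, each with probability at most $3\kappa J_04^{-J_0}\le1/4$. So w.h.p. the market is regular and $H_{J_0}(M_0)\ge n/2$.

Apply Proposition 1 with $\alpha=1/2$ and $J=\lfloor\log(1/\varepsilon)/200\rfloor$, which satisfy (7) for small $\varepsilon_0$. Since $8^{-J}\ge\varepsilon$, we have $T_\varepsilon\ge\tau$. Take $t=\lfloor2^{\gamma Dn/20}\rfloor$ and note that $D=\Omega(\log(1/\varepsilon))$. ∎

In the model of [7], agents are connected by fixed *links*. A blocking pair is *local* if its agents are within distance 2 in the graph of links and matching edges, or if one of them remembers the other. A matching is *locally stable* if it has no local blocking pair. The dynamics resolve a uniformly random local blocking pair.

**Corollary 1.** *Consider a uniform market in which every man–woman pair is linked independently with a fixed positive probability. W.h.p., for every set of additional links and every kind of memory, the local dynamics from the empty matching reach no locally stable matching within $n^{\Omega(n)}$ steps, with probability $1-n^{-\Omega(n)}$.*

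*Proof.* Let $\Gamma$ be the set of randomly linked pairs, and let $1/\kappa$ be the link probability. The market is $\kappa$-smooth. Every blocking pair in $\Gamma$ is local, so the dynamics are $\kappa$-fair. Apply Theorem 1 with $\varepsilon=n^{-2}$. ∎

## 4 Arbitrary Initial Matchings

An initial matching that depends on the preferences can be one step away from stability. We show that this does not help.

**Theorem 2.** *For every $\kappa$ there is $c>0$ such that w.h.p. a uniform market has the following property. For every unstable initial matching and all $\kappa$-fair dynamics,*
$$\Pr[T\ge n^{cn}]\ge1-O\big(1/\sqrt{\log n}\big).$$

Close to stability, the error term $\Delta$ makes regularity useless. We need a finer lower bound on the number of blocking pairs, again for all matchings at once. Let
$$\Lambda=\ln n,\qquad\theta_1=\frac{\Lambda^5}{\sqrt n},\qquad\theta_2=\frac{\Lambda^{12}}{\sqrt n},\qquad k^*=\Big\lfloor\frac n{\Lambda^{30}}\Big\rfloor.$$
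A given pair has $z\le\theta_1$ with probability at most $\Lambda^{11}/n$, and $z\le\theta_2$ with probability at most $\Lambda^{25}/n$.

**Lemma 5.** *W.h.p., a uniform market has the following two properties.*

**(a)** *For $1\le k\le k^*$, any $k$ men and $k$ women span at most $5k\Lambda$ pairs with $z\le\theta_2$.*

**(b)** *Let $M$ be any matching, and let $P$ be a set of $k$ couples that contains all virtual ones, where $1\le k\le k^*$. Let $P_1,P_2\subseteq P$ be disjoint, with $|P_1|+|P_2|\ge k/2$ and $z>\theta_i$ on $P_i$. Then there are at least $k\Lambda^3$ blocking pairs $p$ in which one agent is outside $P$ and one of the following holds:*

1. *the other agent is also outside $P$;*
2. *the other agent is in $P_1$;*
3. *the other agent is in $P_2$, and $z(p)>\theta_1$.*

*Proof.* For (a), the expected number of such pairs is at most $k$. By (3), the bound fails with probability at most $n^{-3k}$. There are at most $n^{2k}$ choices of the agents.

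For (b), fix $M,P,P_1,P_2$ and let $N=n-k$. For given $k$ there are at most $(6n^2)^kN!$ choices. Condition on the costs of the edges in $P$, and assume that they satisfy the hypothesis. Let $a$ and $b$ be the total costs of the men and of the women in $P_1\cup P_2$. Then $a\ge\theta_1^2\ge1/n$, and by (1),
$$\sqrt{ab}\ge|P_1|\theta_1+|P_2|\theta_2.$$

Let $(x_i,y_i)$ be the costs of the $N$ edges outside $P$, and let $\xi=\sum_ix_i$. Given these costs, the number $Z$ of blocking pairs of the three types is a sum of independent indicators. Its mean satisfies
$$\mu\ \ge\ \sum_iy_i(\xi-x_i+a)+b\xi-2\Lambda^{11}|P_2|.$$
With $\beta=1-1/n$, the conditional expectation of $n^{-Z}$ is at most $e^{-\beta\mu}$.

Integrating each $y_i$ over $(0,\infty)$ gives the factor
$$\prod_i\frac1{\beta(\xi+a-x_i)}=O(n^2)\,(\xi+a)^{-N}.$$
To see this, consider the ratios $(\xi+a)/(\xi+a-x_i)$. At most one $x_i$ exceeds $(\xi+a)/2$, and its ratio is at most $n/a\le n^2$. Every other ratio is at most $e^{2x_i/(\xi+a)}$, and these bounds multiply to at most $e^2$.

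The density of $\xi$ on $(0,N)$ is at most $\xi^{N-1}/(N-1)!$. Using $1/(\xi+a)\le n$, we obtain
$$\mathbb E\,n^{-Z}\le\frac{O(n^4)}{(N-1)!}\;e^{2\Lambda^{11}|P_2|}\;\sup_{\xi>0}\Big(\frac{\xi}{\xi+a}\Big)^{N-1}e^{-b\xi/2}.$$
For $\xi<a$, the expression in the supremum is at most $2^{-(N-1)}$. For $\xi\ge a$, it is at most
$$\exp\Big(-\frac{(N-1)a}{2\xi}-\frac{b\xi}2\Big)\le e^{-\sqrt{(N-1)ab}}\le\exp\Big(-\frac{\Lambda^5|P_1|+\Lambda^{12}|P_2|}{2}\Big).$$
As $k\le k^*$, in both cases its product with $e^{2\Lambda^{11}|P_2|}$ is at most $e^{-k\Lambda^5/4}$.

By Markov's inequality, $\Pr[Z<k\Lambda^3]\le e^{k\Lambda^4}\,\mathbb E\,n^{-Z}$. So (b) fails with probability at most
$$\sum_{k\ge1}O(n^5)\,(6n^2)^k\,e^{k\Lambda^4-k\Lambda^5/4}=o(1).$$
This proves the lemma. ∎

*Proof of Theorem 2.* Fix a regular market with the properties of Lemma 5. We first show that the process avoids stability for a long time. This gives it enough attempts to create many singles, after which the potentials of Section 3 take over.

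*Step 1: The process avoids stability for $2^{k^*}$ steps.* Let $k_i$ be the number of couples with $z>\theta_i$, and let $\Phi=k_1+k_2$.

Every matching with $\Phi\ge1$ is unstable. This is clear if there are singles. Otherwise apply Lemma 5(b), with $P=P_1$ consisting of one edge with $z>\theta_1$. If the initial matching has $\Phi=0$, then it is perfect, and the first step creates singles. So we may assume that $\Phi\ge1$ initially.

Suppose $1\le\Phi\le k^*$. Let $P$ consist of the $k=k_1$ couples with $z>\theta_1$. Let $P_2$ consist of those with $z>\theta_2$, and let $P_1=P\setminus P_2$. By (2), the pairs of Lemma 5(b) lower neither $k_1$ nor $k_2$. Types 1 and 2 raise $k_2$, and type 3 raises $k_1$. So at least $k\Lambda^3$ blocking pairs raise $\Phi$.

A pair $p$ can lower $\Phi$ only if both its agents are in $P$ and $z(p)\le\theta_2$. By Lemma 5(a), there are at most $5k\Lambda$ such pairs. Each lowers $\Phi$ by at most 2.

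Let $V=\Lambda^{-\Phi/2}$. Since $5k\Lambda\cdot\Lambda\le k\Lambda^3/(2\kappa)$, the expectation of $V$ does not increase when $1\le\Phi\le k^*$. When $\Phi>k^*$, the next value of $V$ is at most $4^{-k^*}$. By Lemma 2, $\Phi$ reaches 0 within $2^{k^*}$ steps with probability at most $\Lambda^{-1/2}+2^{-k^*}$.

*Step 2: Many agents become single.* Let $m=\lceil n/\Lambda^{32}\rceil$. We claim that from every unstable matching, some sequence of at most $4m$ steps leads to a matching with at least $m$ single men.

Let $s<m$ be the number of single men, and let $r$ be the number of matching edges with $z>\theta_1$. We use two kinds of steps:

- A step between two matched agents raises $s$ by one and lowers $r$ by at most two.
- A step of type 3, in which a single takes the place of one agent of an edge with $z\le\theta_1$, keeps $s$ and raises $r$ by one.

If $s=0$, any blocking pair gives a step of the first kind. If $r\ge s\ge1$, let $P_1$ consist of $s$ edges with $z>\theta_1$, let $P$ consist of $P_1$ and the virtual couples, and let $P_2=\emptyset$. Lemma 5(b) gives a step of the first kind. If $r<s$, let $P_2$ consist of the virtual couples, let $P$ consist of $P_2$ and all $r$ edges with $z>\theta_1$, and let $P_1=\emptyset$. Lemma 5(b) gives a step of one of the two kinds.

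There are at most $m$ steps of the first kind, and they lower $r$ by at most $2m$ in total. The second kind is used only when $r<m$, hence at most $3m$ times. This proves the claim.

The dynamics follow such a sequence with probability at least $(\kappa n^2)^{-4m}=2^{-o(k^*)}$, whatever the history. Divide the first $2^{k^*}$ steps into blocks of length $4m$. Together with Step 1, this shows that with probability $1-O(\Lambda^{-1/2})$ the process has $m$ single men at some time before $T$.

*Step 3: Half of the couples reach a low level.* Restart the clock at that time. Take $J=\lfloor(\log n)/200\rfloor$ and $\alpha=\Lambda^{-32}$. These satisfy (7), and $H_J\ge m\ge\alpha n$. By Proposition 1, $\tau>n^4$ except with probability $o(1/n)$.

Let $\tau'$ be the first time at which $H_{L+D}\ge n/2$. Before $\min(\tau,\tau')$, the matching is crowded and Lemma 4 applies. Since $1\le G\le n\rho^n$,
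$$\Pr[\min(\tau,\tau')>n^4]\le n\rho^n(1-n^{-2})^{n^4}=o(1/n).$$
So $\tau'<\tau$ except with probability $o(1/n)$. In that case, no stable matching occurs up to time $\tau'$.

*Step 4: Instability persists.* We have $J\le L+D\le(\log n)/100$. At time $\tau'$, apply Proposition 1 again, with $L+D$ in place of $J$ and with $\alpha=1/2$. The new value of $D$ is $\Omega(\log n)$. So the matching stays unstable for $n^{\Omega(n)}$ further steps, except with probability $n^{-\Omega(n)}$. ∎

## 5 Upper Bounds

The first bound follows from the existence of a path to stability of linear length. We include the short argument for completeness.

**Theorem 3.** *In every market with strict preferences and $\Gamma=U\times W$, all $\kappa$-fair dynamics satisfy $\mathbb E\,T\le3n(\kappa n^2)^{3n}$ from every initial matching.*

*Proof.* Every blocking pair is chosen with probability at least $1/(\kappa n^2)$. So it suffices to find, from every matching $M$, a path to stability of length at most $3n$.

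Fix a stable matching $M^*$, which is necessarily perfect. The components of $M\triangle M^*$ are alternating cycles and paths, and every path begins and ends with an edge of $M^*$. Let $\phi$ be $|M^*\setminus M|$ plus twice the number of $M^*$-edges on cycles. Then $0\le\phi\le3n$. We show that $\phi$ can be lowered whenever $M$ is unstable.

Suppose there is a path $u_1,w_1,\dots,u_r,w_r$ with $(u_i,w_i)\in M^*$. The single man $u_1$ prefers $w_1$ to his situation in $M$. Assume that $u_i$ prefers $w_i$, but $(u_i,w_i)$ does not block $M$. Then $i<r$, and $w_i$ prefers $u_{i+1}$ to $u_i$. By stability of $M^*$, the man $u_{i+1}$ prefers $w_{i+1}$ to $w_i$. By induction, some $(u_i,w_i)$ blocks $M$. Resolving it lowers $|M^*\setminus M|$ and leaves the cycles unchanged.

If there is no path, resolve any blocking pair. One of its agents lies on a cycle, since otherwise the pair would block $M^*$. That agent's former partner becomes single, so some $M^*$-edge leaves the cycles. At most one edge of $M\cap M^*$ is broken, and it then has a single endpoint, so no $M^*$-edge joins a cycle. Hence $\phi$ falls by at least $2-1$. ∎

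Theorems 2 and 3 and Markov's inequality give the result in the title.

**Corollary 2.** *There is $c>0$ such that w.h.p. a uniform market has the following property. From every unstable matching, random dynamics satisfy $n^{cn}\le T\le n^{7n}$ with probability $1-o(1)$.*

Theorem 1 is tight in the same sense.

**Theorem 4.** *For every $\kappa$ there are $C,\varepsilon_0>0$ with the following property. Consider a regular market with strict preferences, and let $n^{-2}\le\varepsilon\le\varepsilon_0$. If $\varepsilon\ge n^{-1/25}$ or $\Gamma=U\times W$, then all $\kappa$-fair dynamics satisfy $\mathbb E\,T_\varepsilon\le(1/\varepsilon)^{Cn}$ from every initial matching.*

*Proof.* For $\varepsilon<n^{-1/25}$, use Theorem 3. Otherwise let $\eta=\frac12(\varepsilon/64\kappa)^4$.

Before time $T_\varepsilon$, (6) with $j=0$ gives $X(U)Y(W)\ge2\eta n^2$. So $X(U),Y(W)\ge2\eta n$, and at least $\eta n$ agents on each side have cost at least $\eta$. By (R1), these agents span at least $\eta^4n^2/(2\kappa)-\Delta\ge\eta^4n^2/(4\kappa)$ pairs of $\Gamma$ with both costs below $\eta$.

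Each of these pairs blocks, and resolving it increases the number of matching edges with both costs below $\eta$. One of them is chosen with probability at least $\eta^4/(4\kappa^2)\ge\varepsilon^{17}$. This cannot happen $n+1$ times in a row. So from every state, time $T_\varepsilon$ is reached within $n+1$ steps with probability at least $\varepsilon^{17(n+1)}$. ∎

## 6 Conclusion

Random dynamics reach a stable matching with probability 1, but in almost every market they take $n^{\Theta(n)}$ steps to do so. This remains true when a single couple of a stable matching has been separated. From a start that is independent of the preferences, even approximate stability takes exponential time. In dense random networks, locality and memory do not remove the obstacle.

Several questions remain open. Our constant $c$ is very small, and it would be interesting to know whether $\log T/(n\log n)$ converges. Our proofs do not cover best-response dynamics, sparse social networks, or markets with sides of different sizes, whose stable matchings look very different [12]. Finally, fully correlated preferences give polynomial convergence [1], while bounded bias does not. How much correlation does a market need in order to stabilize on its own?
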